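# The Spin Gap of the One-Dimensional Pair-Hopping Model: a Proof of the Weak-Coupling Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-filled chain with pair-hopping amplitude $V>0$ is predicted to have a spin gap of order $te^{-\pi t/V}$. The evidence has been a low-order renormalization group flow and numerical work at $V\gtrsim t$. We prove the prediction, with upper and lower bounds that agree up to powers of $V/t$, for all sufficiently small $V$. A convergent expansion controls the flow down to the crossover scale. Reflection positivity and spin rotation symmetry then force a gap to open at that scale.

## I. Introduction

A weak interaction can give a one-dimensional metal a gap that is invisible in perturbation theory. Its size is usually estimated by following the renormalization group (RG) flow until a coupling is of order one. Unless the model is integrable, the opening of a gap at this scale is an assumption.

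In the pair-hopping model the assumption has been disputed. The Hamiltonian is [1]

$$H=H_0+H_1=-t\sum_{x\sigma}[c^\dagger_{x\sigma}c_{x+1\sigma}+\text{h.c.}]-V\sum_x[c^\dagger_{x\uparrow}c^\dagger_{x\downarrow}c_{x+1\downarrow}c_{x+1\uparrow}+\text{h.c.}].\tag{1}$$

Studies of short chains suggested that the spin gap at half-filling opens only at $V\approx1.4t$ [1,2]. Affleck and Marston [3] predicted instead a gap $\Delta_{\rm s}\sim te^{-\pi t/V}$ at arbitrarily small $V>0$. Sikkema and Affleck [4] supported this with two-loop equations and density matrix calculations on up to 60 sites (see also Ref. [5]). As they note, their data cannot resolve the gap for $V<t$.

Our purpose is to prove this law. We take rings whose length $L$ is a power of two, with antiperiodic (closed-shell) boundary conditions. Let $E(n)$ be the lowest energy of $n$ electrons and, as in Ref. [4], let $\Delta_{\rm s}=E(L+1)-E(L)$. We show the following.

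*There are constants $v_0,C>0$ such that, for $0<V/t<v_0$ and all sufficiently large $L$,*

$$(V/t)^{C}e^{-\pi t/V}\le\Delta_{\rm s}/t\le(V/t)^{-C}e^{-\pi t/V}.\tag{2}$$

*The lower bound holds for the excitation energy of every state of non-zero spin, at any electron number.*

We know of no earlier proof of such a law for a non-integrable fermion chain. The result for the Hubbard chain rests on the Bethe ansatz [6], and Grover's recent gap bounds require strong coupling [7]. Constructive RG treats the gapless repulsive case [8] but cannot follow a coupling that grows. The closest analogue is the recent determination of the mass scale of the classical $O(4)$ model [9], which accompanies proofs of exponential decay in $O(N)$ models [9–11].

The idea is that a gapless $SU(2)$ spin sector has a current algebra of level at least one. The level is proportional to $\sqrt{\chi\rho}$, where $\chi$ is the spin susceptibility and $\rho$ the stiffness. The flow pushes this quantity below one while perturbation theory is still valid. Reflection positivity prevents it from recovering, in the spirit of the $k$-theorem [12]. We turn the resulting obstruction into an inequality for the twist operator [13], and then into a gap. Li [11] also controls a stiffness through an integer-valued flux, by different means.

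In Sec. II we follow the RG flow with error bounds. In Sec. III we use reflection positivity to bound the response to a field. In Sec. IV we study the twist operator beyond the crossover, and in Sec. V we deduce Eq. (2).

We set $t=1/2$, so that $v_{\rm F}=1$, and write

$$\bar g=V/\pi t,\qquad m_x=n_{x\uparrow}-n_{x\downarrow},\qquad m(b)=\sum_xb_xm_x,\qquad\mathcal H=H-E(L).$$

Positive constants $c,C$ are independent of $V$ and $L$. Auxiliary parameters are always fixed first; then $V$ is taken small, and finally $L$ large. The symbol $o(1)$ refers to this order.

## II. Analytical RG with Controlled Errors

### A. Details of the Expansion

The partition function is a Grassmann Gaussian average of $\exp(-\int d\tau H_1)$ with propagator $(-i\omega-\cos k)^{-1}$. Measure $p=(k,\omega)$ from the Fermi points $r\pi/2$, $r=\pm$, and introduce fields $\psi_r$ with propagators

$$G_{\ge j}(p)=\frac{\vartheta(\ell_j|p|)}{-i\omega+r\sin k},\qquad\ell_j=2^j,\qquad G_j=G_{\ge j}-G_{\ge j+1}.\tag{3}$$

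The cut-off $\vartheta$ equals 1 on $[0,1/8]$, vanishes beyond $1/4$, and is of Gevrey class $3/2$. The part of the propagator not contained in $G_{\ge0}$ decays faster than $e^{-|z|^{0.6}}$, where $z=(x,\tau)$, and has a finite determinant bound [15]. We integrate it out first, and then $G_0,G_1,\dots$

Let $\mathcal U_j$ be the resulting effective interaction, convolved with the Gaussian of covariance $G_{\ge j}$. Its kernels are the Wick-ordered vertices. Constants are removed and collected in the free energy per site.

A term with $n$ fields, $a$ derivatives (differences in $x$, derivatives in $\tau$) and kernel $U$ is given the norm

$$\kappa^n\ell_j^{2-n/2-a}\int dy\,\sup_z|U(z,z+y_2,\dots,z+y_n)|\,e^{\sqrt{d/\ell_j}}.\tag{4}$$

Here $d$ is the diameter of the points, $\kappa$ is a large constant, and $U$ may contain delta functions. The sum over terms is $\|\cdot\|_j$. Weights of this kind are used in Ref. [16].

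We use the standard fermionic tree bound (Theorem 1 of Ref. [14] and Theorem 4.5 of Ref. [15]). For a propagator with determinant bound $\delta$ and $L^1$ norm $\alpha$, the $n$th-order term in the effective action of an interaction $\mathcal V$ has norm at most $(C\alpha/\delta^2)^{n-1}\|\mathcal V\|^n$, provided the weight per field is lowered by $C\delta$. A Gaussian convolution costs the same lowering. The proof writes each term as a sum over spanning trees times a determinant. It therefore applies to Eq. (4), whose weight is submultiplicative along a tree.

In our case $\delta\le C\ell_j^{-1/2}$ and $\alpha\le C\ell_j$, and each derivative supplies a factor $\ell_j^{-1}$. For large $\kappa$, the factor $2^{-1/2}$ per field gained in passing to $j+1$ restores the weight. Hence

$$\mathcal U_{j+1}=\mathcal U_j+\mathcal N_j(\mathcal U_j),\qquad\|\mathcal N_j(\mathcal U)\|_{j+1}+\ell_j^2|f_j(\mathcal U)|\le C\|\mathcal U\|_j^2,\tag{5}$$

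where $f_j$ is the contribution of step $j$ to the free energy. Both maps are analytic in a fixed ball. The change in the exponential weight also absorbs any fixed power of $d/\ell_j$.

No norm more than doubles in one step. Any perturbation $\mathcal D_j$ of the flow therefore obeys

$$\|\mathcal D_{j+1}\|_{j+1}\le(2+C\|\mathcal U_j\|_j+C\|\mathcal D_j\|_j)\|\mathcal D_j\|_j.\tag{6}$$

This holds also with the exponential weight omitted.

At finite size and temperature, each step after the first is an identity in a finite Grassmann algebra. We unfold each tree line into its periodic images. All kernels then live on the infinite plane, and the size and temperature enter only through the determinants. The same formulas define the flow at infinite size and zero temperature, which we study first.

### B. Flow of the Couplings

Write $\mathcal U_j=\mathcal P_j+\mathcal R_j$. The local part $\mathcal P_j$ is obtained by Taylor expanding the fields about one point, to first order in two-field terms and to zeroth order in four-field terms. Terms of these degrees containing $(-1)^x$ vanish, since all momenta are at most $1/4$. The two-field term without derivatives vanishes by parity and particle-hole symmetry.

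What remains is two coefficients $z_0,z_1$ of one-derivative terms, and the usual couplings $g_{\rm s},g_\rho,g_3,g_4$, normalized as in Refs. [4,17]. Initially

$$-g_{\rm s},\ g_\rho,\ g_3,\ g_4=\bar g+O(\bar g^2),\qquad z_0,z_1=O(\bar g).$$

Every term of $\mathcal R_j$ has a negative power of $\ell_j$ in Eq. (4). With $\epsilon_j=\|\mathcal U_j\|_j$, this gives

$$\|\mathcal R_j\|_j\le C2^{-j}\bar g+C\sum_{i<j}2^{i-j}\epsilon_i^2.\tag{7}$$

The quadratic part of $\mathcal N_j$ consists of two vertices joined by $n$ lines, with weight $G_{\ge j}^n-G_{\ge j+1}^n$ and no self-contractions. One line contributes nothing local, since $G_j$ vanishes near $p=0$. Two lines of equal chirality give $O(4^{-j})$ by angular integration. Two lines of opposite chirality give $\pm\ln2/2\pi+O(4^{-j})$. A two-field vertex joined by both legs to a local quartic one produces only the forbidden term. The increments in one step are thus those of the one-loop equations [4,17],

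$$\delta g_{\rm s}=-g_{\rm s}^2\ln2,\quad\delta g_\rho=-g_3^2\ln2,\quad\delta g_3=-g_\rho g_3\ln2,\quad\delta g_4=0,\tag{8}$$

and $\delta z_0,\delta z_1$ are bounded quadratic forms in the four $g$'s. All errors are $O(\epsilon_j\|\mathcal R_j\|_j+\epsilon_j^3+2^{-j}\epsilon_j^2)$.

Let $g_j$ be the value of $-g_{\rm s}$ at step $j$. We stop at the first step $j_*$ at which $g_j$ exceeds a small constant $g_*$. We claim that $\epsilon_j\le bg_j$ up to this step, for a large constant $b$.

Assume this through step $j$. The errors are then $O_b(g_j^3+2^{-j}g_j^2)$, so

$$g_{j+1}^{-1}=g_j^{-1}-\ln2+O_b(g_j+2^{-j}).\tag{9}$$

For small $g_*$ it follows that $j\le C/\bar g$, $\sum_{i\le j}g_i^2\le Cg_j$ and $\sum_{i\le j}g_i^3\le Cg_j^2$.

Without errors, the charge couplings started at $g_\rho=g_3=\bar g$ stay in $(0,\bar g]$. The distance $d_j$ from that solution satisfies

$$d_{j+1}\le(1+C\bar g+Cd_j)d_j+O_b(g_j^3+2^{-j}g_j^2).$$

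Since $j\bar g\le C$, iteration gives $d_{j+1}=O_b(g_j^2)$. Likewise $g_4=\bar g+O_b(g_j^2)$. Summing the increments of $z_0,z_1$ and using Eq. (7), we find $\epsilon_{j+1}\le Cg_{j+1}+O_b(g_{j+1}^2)$, with $C$ independent of $b$. Taking $b>2C$ and then $g_*$ small closes the induction.

Equation (9) now shows that $g_j\asymp(g_*^{-1}+j_*-j)^{-1}$, and so $\sum_jg_j\le C\ln(1/\bar g)$. The crossover length is

$$\beta\equiv2^{j_*},\qquad\ln\beta=\pi t/V+O(\ln(t/V)).\tag{10}$$

We use this $\beta$ as our inverse temperature. The flow then terminates before step $j_*$, because no Matsubara frequency survives the cut-off.

The propagator $G_{\ge j}(z)$ is odd. Its periodic images therefore cancel at $z=0$, and their sum has gradient $O(\beta^{-2})$ for $|\tau|\le\beta/2$. Relative to its natural size $\ell_j^{-1}$, the propagator changes by at most $C(\ell_j/\beta)^2(1+|z|/\ell_j)^2$, and the same holds for its derivatives. Differentiating the determinants and using Eq. (6), we see that $\mathcal U_j$ changes by $O(g_j\ell_j^2/\beta^2)$ and $f_j$ by $O(g_j^2/\beta^2)$.

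The same estimates hold at $\beta/2$. The free gas and the first integration contribute changes $O(\beta^{-2})$, so $|f(\beta)-f(\beta/2)|\le C\beta^{-2}$. The derivative of $\beta f$ is at least the ground state energy per site $e_0$. Hence

$$e_0\le2f(\beta)-f(\beta/2)\le f(\beta)+C\beta^{-2}.\tag{11}$$

### C. Response to a Square-Wave Field

Let $A_\ell=m(\xi)$, where $\xi_x=1$ for $1\le x\le\ell$ and $\xi_{x+\ell}=-\xi_x$. Let $e_0+e_\ell(s)$ be the ground state energy per site of $H-sA_\ell$. Let $\chi_\ell$ be the susceptibility per site of $A_\ell$ at inverse temperature $\beta$. In this subsection $\ell=2^{j_0}$ with $2\le\ell\le\beta$.

First insert $\frac12\int d\tau(m_x+m_{x+1})$ and follow it with the linearized flow. In the norm we pin the insertion point and include it in the diameter. The $2k_{\rm F}$ term cancels between the two sites. The only relevant local term is therefore $\zeta_j\sum_r\psi_r^\dagger\sigma^3\psi_r$, with $\zeta_0=1+O(\bar g)$. Let the norm of the rest be $\ell_jr_j$.

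The local term can be joined twice to $\mathcal P_j$ only by lines of equal chirality. Consequently

$$r_j\le C2^{-j}+C\sum_{i<j}2^{i-j}g_i(|\zeta_i|+r_i+g_i),$$

$$|\zeta_{j+1}-\zeta_j|\le Cg_j[(g_j+2^{-j})|\zeta_j|+r_j+g_j].\tag{12}$$

(The last term on each line is included for use in Sec. II D.) These give

$$r_j=O(g_j+2^{-j}),\qquad\zeta_{j+1}-\zeta_j=O(g_j^2+2^{-j}g_j),\qquad\zeta_j=\zeta_0+O(g_j).$$

Finite temperature makes a relative change $O(\ell_j^2/\beta^2)$.

Thus, for complex $s$, the part of the interaction linear in $s$ has norm at most $C|s|\ell_j$. The nonlinear part grows by less than a factor 3 per step and has a source $C|s\ell_j|^2$. It is therefore $O(|s\ell_j|^2)$ as long as $|s|\ell_j\le c$.

For $j>j_0$ we can do better. Split the perturbation into parts $\mathcal O_j$ and $\mathcal E_j$, odd and even in $s$. An odd term changes sign under translation by $\ell$, so it equals half the difference between itself and its translate. Telescoping this difference puts a derivative on the fields at the cost of a factor $\ell$. Odd terms are therefore at worst marginal. While the total norm is below a small $\epsilon$,

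$$\|\mathcal O_j\|_j\le C|s|\ell+C\epsilon\sum_{j_0\le i<j}\|\mathcal O_i\|_i,\qquad\|\mathcal E_{j+1}\|_{j+1}\le(2+C\epsilon)\|\mathcal E_j\|_j+C\|\mathcal O_j\|_j^2.$$

It follows that $\|\mathcal O_j\|_j\le C|s|\ell(\ell_j/\ell)^{1/4}$ and $\|\mathcal E_j\|_j\le C|s\ell|^2(\ell_j/\ell)^{3/2}$.

So $f_j(s)$ is even, analytic and $O(\ell_j^{-2})$ on a disc. Its radius is $c/\ell_j$ for $j\le j_0$, and $c\ell^{-1/4}\ell_j^{-3/4}$ for $j>j_0$. By Cauchy's estimate, the terms beyond $s^2$ add up to $O(s^4\ell\beta)$. A ground state energy is at least the free energy, so Eq. (11) gives

$$e_\ell(s)\ge-\tfrac12\chi_\ell s^2-C\beta^{-2}\qquad\text{for }|s|\le c\ell^{-1/4}\beta^{-3/4}.\tag{13}$$

Cauchy's estimate also gives $|f_j''(0)|\le C(\ell/\ell_j)^{1/2}$ for $j>j_0$. At fixed $\ell$ we may therefore let $V\to0$ term by term, obtaining the zero-temperature free value $\chi_\ell^0$:

$$\lim_{V\to0}\chi_\ell=\chi_\ell^0,\qquad\lim_{\ell\to\infty}\chi_\ell^0=\chi_0\equiv2/\pi.\tag{14}$$

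The second limit holds because the Lindhard function tends to $2/\pi$ at $q=0$ and has only a logarithmic singularity at $q=\pi$.

### D. Spin Correlations at Second Order

Write $(B,B')=\int_0^\beta d\tau\langle B(\tau)B'\rangle$. Take $\ell=2^{j_0}=\beta/M$, with $M$ fixed and large, and put $g=g_{j_0}\asymp1/\ln M$. Let $J_x$ be the spin current on the bond $(x,x+1)$, so that $\sum_xJ_x=\sum_{k\sigma}\sigma\sin k\,n_{k\sigma}$. Define

$$Q_x=i[H,J_x]+\lambda(m_{x+1}-m_x),\qquad\tilde Q_x=\tfrac14(Q_{x-1}+2Q_x+Q_{x+1}).$$

Let $B$ and $B'$ be the sums of $\tilde Q_x$ over $[\ell,2\ell]$ and $[-2\ell,-\ell]$. Let $D$ and $D'$ be their coefficients of $\lambda$. Now $([H,J_x],O)$ is, up to sign, the expectation of $[J_x,O]$, which vanishes for a distant operator $O$. Hence, exactly,

$$(B,B')=\lambda^2(D,D').\tag{15}$$

We follow the insertion $\int d\tau\,\tilde Q_x$, keeping its relevant and marginal local terms. The three-point average cancels those that contain $(-1)^x$.

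The others are fixed by a symmetry. The sum $\sum_x\tilde Q_x$ is the variation of $H_1$ under $c_{k\sigma}\to e^{i\theta\sigma\sin k}c_{k\sigma}$. This transformation preserves every propagator, so the image of the sum at step $j$ is $\partial_\theta\mathcal U_j$. That has no two-field part. Its local quartic part is a fixed non-zero multiple of $g_j\Phi$, where

$$\Phi=i\psi^\dagger_{+\uparrow}\psi_{+\downarrow}\psi^\dagger_{-\downarrow}\psi_{-\uparrow}+\text{h.c.}$$

The local two-field part of the insertion must then be a total derivative. By parity it is $\zeta_j\nabla\sum_r\psi_r^\dagger\sigma^3\psi_r$. This new $\zeta_j$, and the norm $r_j$ of the non-local remainder, again satisfy Eq. (12).

The coefficient $\zeta_j$ is affine in $\lambda$, with slope $1+O(g_*)$. We can thus choose $\lambda=O(1)$ so that $\zeta_{j_0}=0$. By Eqs. (9) and (12), the insertion at step $j$ then differs from the fixed multiple of $g\Phi$ by at most

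$$Cg^22^{|j-j_0|/4}+C2^{-j/2}.$$

Finite temperature adds $O(\ell_j^2/\beta^2)$.

The two insertions in $(B,B')$ are a distance at least $2\ell$ apart. If they are first joined at step $j$, they contribute at most $C\ell\,\ell_j^{-2}e^{-\sqrt{\ell/\ell_j}}$ times the product of their norms. Terms containing a further vertex have an extra factor $Cg_j$. This includes terms that keep uncontracted fields after step $j$: by Eqs. (5) and (6) these reach the free energy at step $i>j$ with relative weight $Cg_i(3/4)^{i-j}$.

What remains is the sum of the four-line contractions of $g\Phi$ with $g\Phi$. It telescopes to the free correlation function, a non-zero constant times $g^2|z|^{-4}$. Integrating over time and summing over the two intervals gives

$$\ell\,|(B,B')|=cg^2+O(g^3)+O(M^{-1})+o(1).$$

For large $M$ and small $V$, Eq. (15) therefore implies

$$|(D,D')|\ge\frac{c}{\ell\ln^2M}.\tag{16}$$

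## III. Reflection Positivity: Bounds on the Susceptibility

Make a Jordan-Wigner transformation for each spin. Cut the ring at two opposite bonds, and exchange particles and holes on one half. The boundary sign $(-1)^{N_\sigma}$ factorizes, since each half has an even number of sites. The Hamiltonian becomes

$$H=H'\otimes1+1\otimes H'-\sum_aF_a\otimes F_a,$$

with real matrices $H',F_a$. This step uses $V>0$. The model is therefore reflection positive [18], with $m_x\to-m_{1-x}$.

We need three standard consequences. First, the Schwarz inequality for the projectors onto the particle number of each half shows that $E(L)$ is the lowest energy. Thus $\mathcal H\ge0$.

Second, there is the chessboard estimate. If $b$ has finite support and takes a constant value $b_I$ on each dyadic interval $I$ of length $\ell$, then

$$m(b)\le\mathcal H-\ell\sum_Ie_\ell(b_I),\tag{17}$$

up to an error that vanishes as $L\to\infty$.

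Third, the Hankel matrix $-(m_{1-y},m_x)$, $x,y\ge1$, is positive semidefinite. Since correlations are summable at positive temperature, there is a positive measure $\mu$ on $(-1,1)$ with

$$(m_0,m_x)=-\int\nu^{x-1}d\mu(\nu)\qquad(x\ge1).$$

Sum this against the autocorrelation of the square wave, which is $1-2|x|/\ell$ for $|x|\le\ell$. We find

$$\chi_\ell=\text{const}+\frac4\ell\int\frac{1-\nu^\ell}{1+\nu^\ell}\frac{d\mu}{(1-\nu)^2},$$

and hence

$$\chi_\ell-\chi_{2\ell}=\frac2\ell\int\frac{(1-\nu^\ell)^3}{(1+\nu^\ell)(1+\nu^{2\ell})}\frac{d\mu}{(1-\nu)^2}\ge0.\tag{18}$$

The same representation gives

$$(D,D')=\frac1{16}\int(1+\nu)^4\nu^{2\ell-4}(1-\nu^{\ell+1})^2d\mu.$$

We have $|1-\nu^{\ell+1}|\le C\ell(1-\nu)$ and $\ell^4(1-\nu^2)^4\nu^{2\ell-4}\le C(1-\nu^\ell)^3$. Therefore $\ell(D,D')\le C(\chi_\ell-\chi_{2\ell})$. Combining Eqs. (14), (16) and (18), we obtain, for large $M$ and small $V$,

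$$\chi_{\beta/M}\le\chi_0-c/\ln^2M.\tag{19}$$

The error $C\beta^{-2}$ in Eq. (13) is harmless at lengths well below $\beta$. To go beyond $\beta$ we must reduce it. We claim that, for fixed $\ell\ge2$ and fixed $R$,

$$e_\ell(s)\ge-\tfrac12\chi_\ell^0s^2-o(\beta^{-2})\qquad(|s|\le R/\beta).\tag{20}$$

The operator $A_\ell$ transfers odd multiples of $\pi/\ell$, never $0$ or $\pi$. Its matrix elements across the Fermi level thus have energy denominators bounded away from zero. Dividing by these denominators, with a smooth cut-off, gives a rapidly decaying Hermitian bilinear $O$ such that $i[O,H_0]-A_\ell$ annihilates the Fermi sea. Expand

$$e^{isO}(H-sA_\ell)e^{-isO}=H+sB_1+s^2B_2+O(|s|^3L).$$

At $V=0$, the expectation of $B_2/L$ in the Fermi sea is $-\chi_\ell^0/2$. As $V,s\to0$, the ground states of $H+sB_1$ and of $H+sB_1+s^2B_2$ have kinetic energy per site tending to its minimum. Their one-body density matrices therefore tend to that of the Fermi sea, and

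$$e_\ell(s)=\tilde e(s)-\tfrac12\chi_\ell^0s^2+o(s^2).$$

Here $\tilde e(s)$ is the change in ground state energy per site caused by $sB_1$. It is concave, with $\tilde e(0)=0$.

For any fixed $R'>R$, Eqs. (13) and (14) give $\tilde e(\pm R'/\beta)\ge-(C+o(1))\beta^{-2}$, with $C$ independent of $R'$. Concavity reduces this bound by the factor $R/R'$ for $|s|\le R/\beta$. Since $R'$ is arbitrary, Eq. (20) follows.

Now let $b$ be any field with support of length $O(\beta)$ and total variation $O(1/\beta)$. Then

$$m(b)\le\mathcal H+\tfrac12\chi_0\sum_xb_x^2+o(1/\beta).\tag{21}$$

To see this, write $b=\bar b+b'$, where $\bar b$ is the average over cells of a large fixed length. Apply Eqs. (17) and (20) to $\bar b/(1-\delta)$, with $\delta$ small. The remainder has $\sum_x|b'_x|=O(1/\beta)$. Comparison with free electrons gives $e_1(\pm\sqrt V)=o(\sqrt V)$, so concavity gives $e_1(s)\ge-o(1)|s|$ for $|s|\le\sqrt V$. Equation (17) with $\ell=1$ then yields $m(b')\le\delta\mathcal H+o(1/\beta)$. Adding the two bounds and using Eq. (14) proves Eq. (21).

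## IV. The Twist Operator Beyond the Crossover

### A. Gaussian Bounds

Let $N$ be large. Consider real functions $\phi(x,\tau)$, $\tau\ge0$, which vanish outside $|x|,\tau\le N$ and are bounded by $N$ together with their first two derivatives. We seek bounds, valid for all such $\phi$, of the form

$$\ln\left\|e^{m(\phi(\cdot/\ell,0))}e^{-N\ell\mathcal H}\right\|\le\frac12\iint[\chi(\partial_\tau\phi)^2+\rho(\partial_x\phi)^2]+\frac1N.\tag{22}$$

By symmetry, such a bound holds at every position and for every spin axis.

We use a complex rotation, as in Ref. [19]. Let $W_\tau$ be a real function of the configuration $\{m_x\}$, with $W_0=m(\phi(\cdot/\ell,0))$ and $W_{N\ell}=0$. It commutes with $H_1$. Differentiate the norm of $e^{W_\tau}e^{-(N\ell-\tau)\mathcal H}\psi$. This bounds the left side of Eq. (22) by the time integral of the largest eigenvalue of

$$-\partial_\tau W-\mathcal H-T_W.\tag{23}$$

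Here $T_W$ is $H_0$ with each matrix element multiplied by $\cosh(\delta W)-1$, and $\delta W$ is the change of $W$ in the hop.

Suppose that $\delta W=\pm w_y$ for a hop on bond $y$. Suppose also that $w_y=O(1/\beta)$ is supported on $O(\beta)$ bonds, and changes by $O(\beta^{-2})$ under a hop or a unit shift of $y$. We may then freeze $w$ on blocks of length $\sqrt\beta$. The kinetic energy of $n$ consecutive bonds is at least $-\chi_0n-C$, so

$$-T_W\le\tfrac12\chi_0\sum_yw_y^2+o(1/\beta).\tag{24}$$

The choice $W_\tau=m(\phi(\cdot/\ell,\tau/\ell))$ now gives Eq. (22) in two cases.

**Case (a):** $\chi=\rho=\chi_0$, for any fixed $N$ and $\ell/\beta$. This follows from Eqs. (21) and (24).

**Case (b):** $\chi=\chi_0-c/\ln^2M$ and $\rho=\chi_0$, for $\ell=\beta M^{-1/8}$, $N=M^{1/200}$ and $M$ large. Split the field in $\partial_\tau W$ into its average over cells of length $\beta/M$ and a remainder. Treat the average by Eqs. (13), (17) and (19), using $(1-N^{-6})\mathcal H$. Treat the remainder by Eq. (21), using $N^{-6}\mathcal H$. The integrated error is

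$$O(N^{-2}+N^2M^{-1/4}+N^{10}M^{-7/4})+o(1)<1/N.$$

### B. A Consequence of Spin Rotation Symmetry

Define integer heights by $h_x-h_{x-1}=m_x$ on the unrolled ring. They are fixed up to a common integer. A hop across $(y,y+1)$ changes only $h_y$ and its periodic images, by $\pm1$.

Let $K$ be the Lorentzian $\ell/\pi(x^2+\ell^2)$, cut off smoothly at $|x|=N^{1/4}\ell$ and normalized to unit sum. Put $\hat h=K*h$. We show that Eq. (22), with $k=(\chi+\rho)/2\chi_0\le1$, implies

$$\operatorname{dist}\big(\langle e^{2\pi i\hat h_y}\rangle,[1-k,1]\big)\le CN^{-\alpha}+2N^2\ell\langle\mathcal H\rangle\tag{25}$$

in *every* normalized state $\psi$. Here $\alpha>0$ is an absolute constant.

We may take $y=0$ and assume $\ell\langle\mathcal H\rangle\le N^{-2}$. The vector $\Psi=e^{-N\ell\mathcal H}\psi$ then has $\|\Psi-\psi\|^2\le1/N$ and $\|\Psi\|^2\ge1-2/N$. The twist is

$$U=e^{2\pi i\hat h_0}=e^{im(\theta)},\qquad\theta_x=2\pi\sum_{x'\ge x}K(x'),$$

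with $x$ restricted to the support of $K$.

Let $w(z)$ be a smooth radial function which equals 1 for $|z|\le\sqrt N$ and falls logarithmically to zero at $|z|=N$. Its Dirichlet integral is $O(1/\ln N)$. Set $Y=\sum_xw(x/\ell,0)S_x^1$. Write $Y=n_Y+F$, where $n_Y$ has integer spectrum and $-\frac12<F\le\frac12$.

For $\lambda\ge1$ we have $|n_Y|\le2e^{-\lambda}\cosh2\lambda Y$. Use Eq. (22) with $\phi=\pm\lambda w$ and $\lambda=c\ln N$. It gives

$$\|n_Y\Psi\|\le Ce^{-\lambda+C\lambda^2/\ln N}\le CN^{-\alpha}.$$

Next put $X=e^{im(\theta)/2}Ye^{-im(\theta)/2}$. On the support of $K$, the operator $e^{i\pi Y}$ reverses $m_x$, and $e^{2\pi iY}$ commutes with all spins. Therefore

$$U=e^{i\pi X}e^{-i\pi Y},\qquad e^{2\pi iX}=e^{2\pi iY}.$$

So $X=n_X+F$, with the same fractional part $F$, and $U=(-1)^{n_X}(-1)^{n_Y}$. Up to $O(N^{-\alpha})$, the expectation of $U$ is thus the real number

$$\langle\Psi,(-1)^{n_X}\Psi\rangle\ge\|\Psi\|^2-2\|n_X\Psi\|^2.\tag{26}$$

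To the same accuracy, we may replace $n_X\Psi$ by

$$(X-Y)\Psi=[S^1(\cos\theta-1)-S^2(\sin\theta)]\Psi,$$

where $S^a(b)=\sum_xb_xS_x^a$. Reversing $\theta$ leaves $\operatorname{Re}\langle U\rangle$ unchanged. Averaging over the two signs therefore removes the cross term in the square.

It remains to bound two variances. Apply Eq. (22) to $\pm N^{-1/4}\phi$ and use $\cosh u\ge1+u^2/2$. For $\phi$ of bounded Dirichlet integral this gives

$$\|m(\phi(\cdot/\ell,0))\Psi\|^2\le\tfrac12\iint[\chi(\partial_\tau\phi)^2+\rho(\partial_x\phi)^2]+CN^{-1/2}.$$

Without the cut-off, $e^{i\theta}$ is the boundary value of a conformal map of the half-plane onto the unit disc, or of its conjugate. The squared modulus of each derivative of this map integrates to the area $\pi$. Cutting off changes these integrals by $O(N^{-\alpha})$. Taking real and imaginary parts, the two variances add up to at most

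$$\frac\pi8(\chi+\rho)+O(N^{-\alpha})=\frac k2+O(N^{-\alpha}).$$

With Eq. (26), this proves Eq. (25).

Two variants will be needed. First, replace $K$ by a convex combination of $K$ and its translate by $\delta\ell$. This changes the Dirichlet integrals, and hence Eq. (25), by $O(\delta)$. Second, the proof that $\langle U\rangle$ is nearly real did not use the shape of $K$. Keeping $K$ fixed and using case (a) with a larger $N$, we get for every $\eta>0$

$$|\langle\sin2\pi\hat h_y\rangle|\le\eta+C_\eta\beta\langle\mathcal H\rangle.\tag{27}$$

### C. Reduction of the Stiffness

In case (b), $1-k\asymp1/\ln^2M$ exceeds $CN^{-\alpha}$ once $M$ is large. Fix such an $M$ and its kernel $K$. There is then a constant $c_1>0$ with

$$\langle\cos2\pi\hat h_y\rangle\ge c_1-C\beta\langle\mathcal H\rangle.\tag{28}$$

We use this to lower $\rho$ at lengths $\ell=R\beta$, for any given $N$ and large fixed $R$. With $\phi_x=\phi(x/\ell,\tau/\ell)$, take

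$$W_\tau=m(\phi)+\frac{a(\tau)}{2\pi}\sum_x(\phi_{x+1}-\phi_x)\sin2\pi\hat h_x,\qquad a(\tau)=c_1\min(1,\tau\sqrt R/\ell).$$

A hop changes $W$ by $\pm w_y+O_N(1/R\ell)$, where

$$w_y=(\phi_{y+1}-\phi_y)(1-a\gamma_y),\qquad\gamma=K*\cos2\pi\hat h.$$

When $a=c_1$, Eq. (28) gives

$$(1-a\gamma_y)^2\le1+c_1^2-2c_1\gamma_y\le1-c_1^2+C\beta\mathcal H.$$

The initial time interval, on which $a<c_1$, costs only $O_N(R^{-1/2})$.

The sine terms in $\partial_\tau W$ are bounded by Eq. (27). Their constant part integrates to $O_N(\eta)$. All the extra multiples of $\mathcal H$ in Eq. (23) have total coefficient $O_{N,\eta}(R^{-1/2})$. They are absorbed by slightly rescaling the field in Eq. (21).

Choosing $\eta$ small and then $R$ large, we obtain Eq. (22) with $\chi=\chi_0$ and $\rho=(1-c_1^2)\chi_0$. Put $c_0=c_1^2/2$. For every large $N$, every sufficiently large fixed $\ell/\beta$, and the corresponding kernel $K$, Eq. (25) becomes

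$$\operatorname{dist}\big(\langle e^{2\pi i(K*h)_y}\rangle,[c_0,1]\big)\le CN^{-\alpha}+2N^2\ell\langle\mathcal H\rangle.\tag{29}$$

The constant $c_0$ does not depend on $N$, $\ell/\beta$ or $V$.

## V. Bounds on the Spin Gap

### A. Measuring the Height

Let $v$ be a real function of the configuration. Let $|\nabla v|^2$ be the sum of its squared changes under the moves $h_y\to h_y\pm1$. To *measure $v$ with precision $\delta$* will mean to split a state into the pieces $p_n(v)\psi$, $n\in\mathbb Z$, where

$$p_n(v)=\cos\tfrac\pi2(v/\delta-n)\quad\text{for }|v/\delta-n|\le1,$$

and $p_n=0$ otherwise.

Since $\sum_np_n^2=1$, the average distribution of configurations is unchanged. A matrix element of $\mathcal H$ joining values $v$ and $v'$ is multiplied by $1-\frac12\sum_n[p_n(v)-p_n(v')]^2$. This is the localization formula of Ref. [20]. It shows that the energy, averaged over outcomes, rises by at most

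$$C\delta^{-2}\langle|\nabla v|^2\rangle.\tag{30}$$

Measuring $(K*h)_y$ costs $O(1/\ell)$. We now construct a substitute that is much cheaper to measure. For every $\eta>0$ there is a field $u$, with $u-h$ a function of the configuration, such that

$$\langle|(K*u)_y-(K*h)_y|\rangle\le\eta,\qquad\ell\langle|\nabla(K*u)_y|^2\rangle\le\eta.\tag{31}$$

This holds for a kernel of given shape, all sufficiently large fixed $\ell/\beta$, and all states with $\langle\mathcal H\rangle\le1/\ell$.

Choose $n$ with $(1-c_0^2)^n\ll\eta$. Then choose $N$ large, and finally widely separated lengths $\beta\ll\Lambda_1\ll\dots\ll\Lambda_n\ll\ell$, with kernels $K_1,\dots,K_n$. Below, "small" means arbitrarily small for suitable choices of $N$ and of these ratios.

Let $Z$ be an average over $y$ of $e^{2\pi i(K_j*h)_y}$, with weights at most $C/\Lambda$, where $\Lambda_j\ll\Lambda\le\ell$. Then $|\nabla Z|^2\le C/\Lambda$. Measure its real and imaginary parts with precision $\delta$. In each outcome $Z$ lies within $3\delta$ of its expectation, to which Eq. (29) applies by convexity. In the original state, therefore,

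$$\langle\operatorname{dist}(Z,[c_0,1])\rangle\le3\delta+CN^{-\alpha}+CN^2\Lambda_j/\delta^2\Lambda,\tag{32}$$

which can be made small.

Now define

$$u^0=h,\qquad v^j=K_j*u^{j-1},\qquad u^j=u^{j-1}-\frac{c_0}{2\pi}\sin2\pi v^j,\qquad u=u^n.$$

The difference $v^j-K_j*h$ is a sum of averages of $\sin2\pi v^i$ with $i<j$. By induction and Eq. (32) it is small in mean. The same holds for $K*(u-h)$, which proves the first bound in Eq. (31).

A hop at $y$ changes $u^j$ by a function of $\ell^1$ norm at most $2^j$, supported within $2N\Lambda_j$ of $y$. Let its sum be $\pm\mu_j(y)$. The resulting change of $v^{j+1}$ is $\pm\mu_j(y)K_{j+1}(\cdot-y)$, up to a small $\ell^1$ error. Linearizing the sine gives, up to a uniformly small error,

$$\mu_n(y)=\prod_{j=1}^n[1-c_0\gamma_j(y)],\qquad\gamma_j=K_j*\cos2\pi v^j.$$

Thus $\ell|\nabla(K*u)_0|^2$ differs from $2\ell\sum_yK(y)^2\mu_n(y)^2$ by a small amount.

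On an interval of length $\sqrt{\Lambda_1\Lambda_2}$, every factor except the first is nearly constant. The square of the first is at most $1+c_0^2-2c_0\gamma_1$. By Eq. (32), its average over the interval is at most $1-c_0^2$, up to an error small in mean. Repeating this for $j=2,\dots,n$ bounds the expectation by $C(1-c_0^2)^n$ plus a small error. This proves Eq. (31). The reduction at each scale is a variational form of the screening step in Kosterlitz's recursion [21].

### B. The Lower Bound

By case (a) and the first variant of Eq. (25), we can fix a kernel shape and numbers $\delta>0$ and $0<\epsilon<10^{-3}$ with the following property. For any fixed $\ell/\beta$, and any convex combination $\bar h$ of $\hat h_y$ and $\hat h_{y+\delta\ell}$,

$$\langle\mathcal H\rangle\le\epsilon/\ell\quad\Longrightarrow\quad\langle\cos2\pi\bar h\rangle\ge-\tfrac12.\tag{33}$$

Next fix a large ratio $\Lambda/\ell$, then a small $\eta$, and then $\ell/\beta$ so that Eq. (31) holds. We take $\delta$, $\epsilon$ and these ratios to be powers of two.

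Suppose that some state has $\sum_xm_x=q\ge1$ and $\langle\mathcal H\rangle\le\epsilon/8\ell$. Since $h_{x+L}=h_x+q$, the smoothed height must pass through $\frac12$. We locate such a point by bisection.

For a dyadic interval $I$ with $\ell\le|I|\le L$, let $\bar h_I$ be the mean of $\hat h_y$ over the grid points $y\in\delta\ell\,\mathbb Z$ in $I$. It satisfies $|\nabla\bar h_I|^2\le C/|I|$. After each measurement in the bisection we keep an outcome of lowest energy.

First measure $\bar h_{(0,L]}$ modulo 1 with precision $\epsilon$, using the periodic version of the $p_n$. The cost vanishes as $L\to\infty$. On the support of the outcome we can fix the additive integer in $h$ so that $\bar h_{(0,L]}$ lies in one interval of length $2\epsilon$. The means over successive periods differ by $q$. There are therefore adjacent intervals $I,I'$ of length $L$ with

$$\bar h_I\le\tfrac12+\gamma,\qquad\bar h_{I'}\ge\tfrac12-\gamma\tag{34}$$

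throughout the support, where $\gamma=2\epsilon$.

Now measure the means over the four halves of $I$ and $I'$. In any one configuration of the outcome, some adjacent pair of halves satisfies Eq. (34). That pair then satisfies it throughout the support, with $\gamma$ increased by twice the precision.

Continue down to intervals of length $\Lambda$, using precision $\epsilon2^{-j/4}$ at length $2^j\Lambda$. The final $\gamma$ is below $15\epsilon$. By Eq. (30), the total cost is

$$\frac C{\epsilon^2\Lambda}\sum_{j\ge0}2^{-j/2}\le\frac\epsilon{4\ell}$$

for large $\Lambda/\ell$. The energy is now at most $\epsilon/2\ell$.

Finally, measure $v_y=(K*u)_y$ with precision $\epsilon$ at all $2\Lambda/\delta\ell$ grid points of $I\cup I'$. By Eqs. (30) and (31), the mean over outcomes of

$$\ell\langle\mathcal H\rangle+\sum_y\langle|v_y-\hat h_y|\rangle$$

is at most $\epsilon/2+C\eta\Lambda/\delta\ell\epsilon^2$. This is below $\epsilon$ for small $\eta$. Choose an outcome in which this quantity is at most $\epsilon$.

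In that outcome there are numbers $a_y$ with $\langle|\hat h_y-a_y|\rangle\le2\epsilon$. By Eq. (34), one of them is at most $\frac12+17\epsilon$ and one is at least $\frac12-17\epsilon$. A convex combination of two neighbouring $a_y$ therefore lies within $17\epsilon$ of $\frac12$. For the same combination of heights,

$$\langle\cos2\pi\bar h\rangle\le-1+38\pi\epsilon<-\tfrac12,$$

contradicting Eq. (33). Every multiplet of non-zero spin thus has

$$\mathcal H\ge\epsilon/8\ell=c/\beta.\tag{35}$$

### C. The Upper Bound

We show that the ground state momentum distribution $n_k$ has a sharp step. Take $\ell=2^{j_0}\asymp\bar g^{C_1}\beta$, with $C_1$ large. Let $\varphi\ge0$ be a Gevrey bump supported in $[0.06,0.07]$.

Insert the two-field vertex $2\omega\varphi(\ell k)\varphi(\ell\omega)\psi^\dagger_{+\uparrow}\psi_{+\uparrow}$. It involves only fields that survive to step $j_0$, where its norm is $O(1)$. Its free expectation per unit area is of order $\ell^{-2}$. By Eqs. (5) and (6), the correction is at most

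$$C\sum_{j\ge j_0}\ell_j^{-2}g_j3^{j-j_0}=O(g_*\ell^{-2}).$$

On this window $2\omega k/(k^2+\omega^2)>0.98$. The weighted mean of $2\omega\operatorname{Re}\mathcal G$ therefore exceeds $0.9$, where $\mathcal G$ is the full thermal Green's function.

Write $\mathcal G=\int d\mu_k(\nu)/(\nu-i\omega)$, with $\mu_k$ a probability measure. Since $\beta\omega\to\infty$,

$$\frac{2\omega\nu}{\nu^2+\omega^2}\le\frac1{1+e^{-\beta\nu}}+o(1).$$

So the thermal $n_k$, averaged over this window above $k_{\rm F}$, is at most $0.1+o(1)$.

To pass to the ground state, add $sF$ to $H$, where $F=\sum_k\varphi(\ell k)n_{k_{\rm F}+k,\uparrow}$. Its kernel has bounded $\ell^1$ norm. Equation (6), without weights, bounds the perturbation by $|s|\ell_j\bar g^{-C}$, with $C$ independent of $C_1$. Enlarging $C$, the free energy is therefore analytic for $|s|\le\bar g^C/\beta$. There it differs from its linear approximation by at most $Cj_*\beta^{-2}$.

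Apply the variational principle at both signs of $s$, together with Eq. (11). The ground state and thermal values of $F/L$ then differ by at most $Cj_*\bar g^{-C}/\beta$, which is $o(1/\ell)$ for large $C_1$. In any ground state the averaged $n_k$ is thus below $0.2$. By particle-hole symmetry it is above $0.8$ in the mirror window below $k_{\rm F}$.

On the other hand, a gap smooths the step. Take a ground state with $L$ electrons and definite momentum, and put $\Delta=\min(\Delta_{\rm s},1)$. We use the argument of Ref. [22]. The function $\langle\{c_x(t'),c_0^\dagger\}\rangle$ contains no frequencies in $(-\Delta,\Delta)$. For $x\ne0$, the Lieb-Robinson bound makes it at most $C|t'|e^{C|t'|-|x|}$. Integrating against $e^{-\Delta t'^2/4|x|}/t'$ extracts the sign of the frequency, and gives

$$|\langle c_0^\dagger c_x\rangle|\le Ce^{-c\Delta|x|}.$$

Hence $n_k$ lies within $0.1$ of a bounded trigonometric polynomial of degree $C\Delta^{-1}\ln(2/\Delta)$. This polynomial falls by at least $0.4$ over an interval shorter than $1/\ell$. Bernstein's inequality requires its degree to be at least $c\ell$, so

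$$\Delta_{\rm s}\le C\ln\ell/\ell\le\bar g^{-C}/\beta.\tag{36}$$

Equations (10), (35) and (36) prove Eq. (2).

## VI. Conclusions

We have shown that the half-filled pair-hopping chain has a spin gap at every sufficiently small $V>0$, with

$$\ln(t/\Delta_{\rm s})=\pi t/V+O(\ln(t/V)).$$

This excludes the gapless weak-coupling phase of Refs. [1,2] and confirms the exponent of Refs. [3,4]. It also justifies, up to powers of $V/t$, the identification of the gap with the scale at which $|g_{\rm s}|$ reaches a fixed value.

We have not estimated $v_0$, so the proof makes no statement at $V\approx t$, where the numerical evidence of Ref. [4] applies. Nor does it determine the power in the prefactor, for which the two-loop equations predict $\sqrt{V/t}$.
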